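# Rationality of the moduli of curves of genus nine and of K3 double covers of P¹ × P¹

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space $M_9$ of curves of genus nine is rational over $\mathbb Q$. We also prove that the moduli space of curves of bidegree $(4,4)$ on $\mathbb P^1\times\mathbb P^1$ is rational. This settles one of the two cases left open by Ma among the 75 moduli spaces of K3 surfaces with a non-symplectic involution. Both proofs use a canonical marking to put the equations in a normal form with free coefficients and finite ambiguity.

## 1. Introduction

### Curves

In 1915 Severi proved that $M_g$ is unirational for $g\le 10$, and suggested that it is rational, or at least unirational, in general. This fails for large $g$ by work of Harris, Mumford and Eisenbud. Unirationality is now known for $g\le 14$, by Sernesi, Chang–Ran and Verra; see the survey [Ve]. Farkas and Verra recently proved that $M_{16}$ is uniruled [FV].

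Much less is known about rationality. It was proved by Igusa for $g=2$ [Ig], by Shepherd-Barron for $g=4,6$ [SB1, SB3], and by Katsylo for $g=5,3$ [K1, K2]. To my knowledge, no $M_g$ with $g\ge 7$ has been proved rational.

**Theorem A.** *The moduli space $M_9$ is rational over $\mathbb Q$, and hence over every field of characteristic zero.*

### K3 surfaces with an involution

By Nikulin's classification, complex K3 surfaces with a non-symplectic involution form 75 families $\mathcal M_{r,a,\delta}$. Ma [Ma1], extending work of Kondō, Shepherd-Barron and Dolgachev–Kondō, proved that 73 of them are rational. He left open $\mathcal M_{1,1,1}$ and $\mathcal M_{2,2,0}$. These are birational to the moduli spaces of plane sextics and of $(4,4)$ curves on $\mathbb P^1\times \mathbb P^1$, respectively [Ma1, §1]. His rationality theorem for curves of bidegree $(a,b)$ with $ab$ even [Ma2] requires $a\ne b$.

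**Theorem B.** *Let $Q=\mathbb P^1\times\mathbb P^1$ over $\mathbb C$, and let $G$ be $\operatorname{Aut}(Q)$ or its identity component. Then $|\mathcal O_Q(4,4)|/G$ is rational. In particular, $\mathcal M_{2,2,0}$ is rational.*

The cases of $M_7$, $M_8$ and plane sextics are not settled here.

### Method

The strategy resembles that of Miranda and Zanardini [MZ]. They mark a bisection on a rational elliptic surface of index two, which presents the surface as a double cover of $\mathbb P^1\times\mathbb P^1$. They then use the marking to normalize the equation of the branch curve. The remaining coefficients are free, and the residual group is small enough for the quotient to be described directly.

Choosing a marking usually replaces a moduli space by a cover, and so gives only unirationality of the unmarked space. We therefore use markings that the object itself determines.

* A general curve of genus nine is cut out on the Lagrangian Grassmannian by a five-dimensional space of linear forms. This space carries an alternating form, and its radical is the marking.
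* A $(4,4)$ curve is given by a harmonic quartic in four variables. The marking is the set of eigenlines of a quadratic covariant.

Kernels of alternating forms of odd size were used for plane curves by Shepherd-Barron [SB2]. Diagonalization of a linear covariant was used for orthogonal invariants in [GHP].

## 2. Two standard lemmas

The ground field $k$ has characteristic zero. Varieties are geometrically irreducible, and statements about points, orbits and stabilizers refer to geometric points. We write $\sim$ for birational equivalence over $k$.

If a linear algebraic group $G$ acts on $X$, then $X/G$ denotes a model of $k(X)^G$. By Rosenlicht's theorem, it can be taken to be the geometric quotient of a dense invariant open set. An action is *generically free* if a general point has trivial stabilizer. A faithful action of a finite group is generically free.

The following tools are standard; see [BK, Bö].

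**Lemma 1 (slices).** *Let $H\subset G$ be a closed subgroup and $Z\subset X$ a locally closed $H$-stable subvariety. Suppose that $GZ$ is dense in $X$, and that $z\in Z$ and $gz\in Z$ imply $g\in H$. Then $X/G\sim Z/H$.*

*Proof.* The subvariety $Z$ meets every dense $G$-stable open set, so there is an induced map $Z/H\dashrightarrow X/G$. It is dominant and generically injective, hence birational. ∎

**Lemma 2 (no-name lemma).** *Let $G$ act generically freely on $X$, and let $\mathcal F$ be a $G$-linearized vector bundle of rank $r$ on $X$. Then*
$$\mathcal F/G\sim (X/G)\times\mathbb A^r,\qquad \operatorname{Gr}(s,\mathcal F)/G\sim (X/G)\times\mathbb A^{s(r-s)}.$$

*Proof.* A dense invariant open subset of $X$ is a $G$-torsor over its quotient. The bundle descends to that quotient and is trivial on a dense open subset of it. ∎

We also use the following elementary fact:

$$\text{the quotient of }\mathbb A^n\times\mathbb A^n\text{ by the exchange of factors is rational.}\tag{1}$$

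Indeed, with $d_i=x_i-y_i$, its function field is generated by the $2n$ functions $x_i+y_i$, $d_1^2$, and $d_i/d_1$ for $i\ge2$.

## 3. Proof of Theorem A

In this section $k=\mathbb Q$.

### 3.1. Mukai's model

Let $W$ have a symplectic basis $e_1,e_2,e_3,f_1,f_2,f_3$. Put
$$V=\ker\big(\wedge^3W\to W\big),\qquad G=\operatorname{GSp}(W)/\mathbb G_m,$$
where the map is contraction with the symplectic form. Then $\dim V=14$, and $G$ is the adjoint group $\operatorname{PSp}_6$, of dimension 21. The Lagrangian Grassmannian $\operatorname{LG}(3,6)$ is a sixfold in $\mathbb P(V)$.

We use the following result of Mukai [Mu]; see also [CL] and [Sw, §§1–2].

**Theorem (Mukai).** *A general curve of genus nine is a transversal section $\operatorname{LG}(3,6)\cap\mathbb P(P)$, where $P\subset V$ is a nine-dimensional subspace, unique up to $G$. Thus the moduli map $\operatorname{Gr}(9,V)/G\dashrightarrow M_9$ is birational.*

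The moduli map is defined over $\mathbb Q$. Birationality can be checked after extending the ground field, so the map is birational over $\mathbb Q$.

We need coordinates on $V$. With indices modulo 3, put $e^i=e_{i+1}\wedge e_{i+2}$ and $f^i=f_{i+1}\wedge f_{i+2}$. Write $e_{123}=e_1\wedge e_2\wedge e_3$, and likewise $f_{123}$. The elements of $V$ are
$$(a,X,Y,b)=a\,e_{123}+\sum X_{ij}\,e^i\wedge f_j+\sum Y_{ij}\,f^i\wedge e_j+b\,f_{123},$$
where $X$ and $Y$ lie in the six-dimensional space $S$ of symmetric $3\times3$ matrices.

The wedge product $V\times V\to\wedge^6W$ is the nondegenerate alternating form
$$\Omega\big((a,X,Y,b),(a',X',Y',b')\big)=ab'-ba'-\operatorname{tr}(XY')+\operatorname{tr}(YX').$$
The group $\operatorname{GSp}(W)$ preserves $\Omega$ up to scalars. Passing from $P$ to $\Pi=P^\perp$ therefore gives
$$M_9\sim\operatorname{Gr}(5,V)/G.\tag{2}$$

### 3.2. The canonical marking

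Let $h\in\operatorname{SL}_3$ act on $\langle f_1,f_2,f_3\rangle$ by the matrix $h$, and on $\langle e_1,e_2,e_3\rangle$ by its inverse transpose $h^{-T}$. Let $\tau$ exchange $e_i$ and $f_i$ for all $i$. It is a symplectic similitude with multiplier $-1$. On $V$ we have
$$h(a,X,Y,b)=(a,\ hXh^T,\ h^{-T}Yh^{-1},\ b),\qquad \tau(a,X,Y,b)=(b,Y,X,a).$$

These elements generate
$$H=\operatorname{SL}_3\rtimes\langle\tau\rangle,\qquad \tau h\tau=h^{-T}.$$
A scalar $\lambda$ in $H\subset\operatorname{GSp}(W)$ satisfies $\lambda^2=\lambda^3=1$. Hence $H$ embeds in $G$.

Put $v=e_{123}+f_{123}$. The next lemma is classical (compare [IR]). We include the proof because the exact stabilizer matters.

**Lemma 3.** *The stabilizer of $[v]\in\mathbb P(V)$ in $G$ is $H$, and the orbit $G[v]$ is open.*

*Proof.* Clearly $H$ fixes $v$. For $\xi\in W^*$, the bivector $\iota_\xi v$ has rank at most two exactly when $\xi$ vanishes on $\langle e_1,e_2,e_3\rangle$ or on $\langle f_1,f_2,f_3\rangle$. So a similitude fixing $[v]$ preserves or exchanges these two subspaces.

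After composing with $\tau$ if necessary and rescaling, it is symplectic and has the form $\operatorname{diag}(h^{-T},h)$ with $h\in\operatorname{GL}_3$. Since it fixes $[v]$, we have $\det h=\pm1$. Multiplying by the scalar $-1$ if necessary gives $\det h=1$. Thus the stabilizer is $H$.

The orbit has dimension $21-8=13=\dim\mathbb P(V)$, so it is open. ∎

Let $E=\{(0,X,Y,0)\}=S\oplus S$. This subspace is $H$-stable, $\Omega|_E$ is nondegenerate, and
$$v^\perp=\{a=b\}=\langle v\rangle\oplus E.$$

**Proposition 4.** $M_9\sim\operatorname{Gr}(4,E)/H$.

*Proof.* Let $Z\subset\operatorname{Gr}(5,V)$ consist of those $\Pi$ for which the radical of $\Omega|_\Pi$ is exactly $\langle v\rangle$. Such a $\Pi$ satisfies $v\in\Pi\subset v^\perp$. Hence $\Pi=\langle v\rangle\oplus L$, where $L=\Pi\cap E$ has dimension four and $\Omega|_L$ is nondegenerate. Conversely, every such $L$ gives a point of $Z$. So $Z$ is $H$-equivariantly isomorphic to a dense open subset of $\operatorname{Gr}(4,E)$.

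An alternating form in five variables has rank at most four. On the open subset of $\operatorname{Gr}(5,V)$ where $\Omega|_\Pi$ has rank four, the radical defines a $G$-equivariant morphism to $\mathbb P(V)$. The inverse image of the open orbit $G[v]$ is $GZ$. Thus $GZ$ is open and nonempty.

Finally, if $\Pi$ and $g\Pi$ both lie in $Z$, then $g$ fixes $[v]$, so $g\in H$ by Lemma 3. Now apply Lemma 1 and (2). ∎

### 3.3. Dividing by the centre of SL₃

Let $B=\operatorname{Gr}(4,S)\times\operatorname{Gr}(4,S)$, with tautological bundles $\mathcal A$ and $\mathcal A'$ of rank four. The group $H$ acts on $B$ by
$$h(A,A')=(hAh^T,\ h^{-T}A'h^{-1}),\qquad \tau(A,A')=(A',A).$$

For general $L\subset S\oplus S$, both projections $L\to S$ are injective. Then $L$ is the graph of an isomorphism $\varphi:A\to A'$ between their images. This identifies a dense $H$-stable open subset of $\operatorname{Gr}(4,E)$ with the bundle
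$$\mathcal I=\operatorname{Isom}(\mathcal A,\mathcal A')\longrightarrow B.$$
The involution $\tau$ sends $(A,A',\varphi)$ to $(A',A,\varphi^{-1})$.

The normal subgroup $\mu_3\subset\operatorname{SL}_3\subset H$ acts trivially on $B$. An element $\zeta\in\mu_3$ acts on $\mathcal A$ by $\zeta^2$ and on $\mathcal A'$ by $\zeta^{-2}$. It therefore multiplies $\varphi$ by $\zeta^{-4}=\zeta^{-1}$. We must divide by this action before we can use Lemma 2.

Put
$$\bar H=H/\mu_3=\operatorname{PGL}_3\rtimes\langle\tau\rangle,\qquad \mathcal F=\wedge^3\mathcal A\oplus\wedge^3\mathcal A'.$$
The bundle $\mathcal F$ has rank eight. It is an $H$-stable subbundle of $B\times\wedge^3E$, with $\tau$ exchanging the two summands. The subgroup $\mu_3$ acts trivially on it, so $\mathcal F$ is $\bar H$-linearized.

**Proposition 5.** $\operatorname{Gr}(4,E)/H\sim\operatorname{Gr}(4,\mathcal F)/\bar H$.

*Proof.* Consider the morphism over $B$
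$$\mathcal I\longrightarrow\mathcal J=\operatorname{Isom}(\wedge^3\mathcal A,\wedge^3\mathcal A'),\qquad \varphi\longmapsto\wedge^3\varphi.$$
Taking graphs identifies $\mathcal J$ with a dense $\bar H$-stable open subset of $\operatorname{Gr}(4,\mathcal F)$, on which $\tau$ again acts by inversion. The morphism is $H$-equivariant because $\wedge^3$ respects compositions and inverses.

In local frames the morphism is the homomorphism
$$\operatorname{GL}_4\to\operatorname{GL}_4,\qquad M\mapsto\det(M)\,M^{-T}.$$
Its kernel consists of the scalars $\lambda$ with $\lambda^3=1$. It is therefore surjective, by dimension. So the fibres of $\mathcal I\to\mathcal J$ are exactly the $\mu_3$-orbits, and $\mathcal J=\mathcal I/\mu_3$. Dividing by $\bar H$ proves the claim. ∎

### 3.4. The normal form

Let $\Sigma\subset\operatorname{SL}_3(\mathbb Q)$ be the group of signed permutation matrices of determinant one. It has order 24. It maps isomorphically onto the group $\mathfrak S_4\subset\operatorname{PGL}_3$ of projectivities permuting the four points $[1:\pm1:\pm1]$.

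Let
$$\Gamma=(\Sigma\times\Sigma)\rtimes\mathbb Z/2,$$
where $\mathbb Z/2$ exchanges the factors. This group acts linearly on the space $\operatorname{Mat}_3$ of $3\times 3$ matrices, by $m\mapsto s_1ms_2^T$ and $m\mapsto m^T$.

The action on $\mathbb P(\operatorname{Mat}_3)$ is faithful. To see this, restrict it to the locus $\mathbb P^2\times\mathbb P^2$ of matrices of rank one. There $\Sigma\times\Sigma$ acts faithfully factor by factor, and the other elements of $\Gamma$ exchange the factors.

**Proposition 6.** *The group $\bar H$ acts generically freely on $B$, and $B/\bar H\sim\mathbb P(\operatorname{Mat}_3)/\Gamma$.*

*Proof.* The annihilator of a four-dimensional subspace of $S$ is a pencil of plane conics. A general pencil has four base points in general position and is determined by them. The subspace
$$A_0=\{X\in S: X_{11}=X_{22}=X_{33}\}$$
corresponds to the pencil $\{\sum c_ix_i^2:\sum c_i=0\}$, whose base points are $[1:\pm1:\pm1]$. Hence $A_0$ has an open $\operatorname{PGL}_3$-orbit in $\operatorname{Gr}(4,S)$, with stabilizer $\Sigma$.

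It follows that
$$\pi:\operatorname{PGL}_3\times\operatorname{PGL}_3\to B,\qquad (g_1,g_2)\mapsto(g_1A_0g_1^T,\ g_2A_0g_2^T)$$
identifies a dense open subset of $B$ with the quotient by right multiplication by $\Sigma\times\Sigma$. The action of $\bar H$ lifts to
$$h(g_1,g_2)=(hg_1,\ h^{-T}g_2),\qquad \tau(g_1,g_2)=(g_2,g_1).$$

The lifted $\operatorname{PGL}_3$-action is free, and its quotient map is
$$(g_1,g_2)\longmapsto m=g_1^Tg_2\in\operatorname{PGL}_3\subset\mathbb P(\operatorname{Mat}_3).$$
Right multiplication by $(s_1,s_2)$ induces $m\mapsto s_1^Tms_2$, and $\tau$ induces $m\mapsto m^T$. This proves $B/\bar H\sim\mathbb P(\operatorname{Mat}_3)/\Gamma$.

For general $(g_1,g_2)$, the point $m$ has trivial stabilizer in $\Gamma$. Suppose that $\gamma\in\bar H$ fixes $\pi(g_1,g_2)$. Then $\gamma(g_1,g_2)=(g_1s_1,g_2s_2)$ for some $s_1,s_2\in\Sigma$.

If $\gamma\notin\operatorname{PGL}_3$, this gives $m^T=s_1^Tms_2$, which is impossible. So $\gamma\in\operatorname{PGL}_3$ and $m=s_1^Tms_2$. This forces $s_1=s_2=1$, and then $\gamma=1$. ∎

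**Remark.** These reductions give explicit equations. An open subset of $\operatorname{LG}(3,6)$ consists of the points $(1,X,\operatorname{adj}X,\det X)$. We may normalize $A=A_0$ and write $\varphi(\alpha)=mM(\alpha)m^T$, with $m\in\operatorname{SL}_3$ and $M\in\operatorname{GL}(A_0)$. Over $\bar k$, a general curve of genus nine then has the affine model
$$\Big\{X\in S:\ \det X=1,\quad \operatorname{tr}(\alpha X^{-1})=\operatorname{tr}\big(M(\alpha)\,m^TXm\big)\ \text{ for all }\alpha\in A_0\Big\}.$$
The pair $(m,M)$ has $8+16=24$ parameters, and the curve determines it up to finitely many choices.

### 3.5. Conclusion

Put $Y_\Gamma=\mathbb P(\operatorname{Mat}_3)/\Gamma$. Propositions 4, 5 and 6, together with Lemma 2 for $\mathcal F$, give
$$M_9\sim Y_\Gamma\times\mathbb A^{16}.\tag{3}$$

Using $\Sigma\cong\mathfrak S_4$, let $\Gamma$ act on $U=k^4\oplus k^4$ by permuting the coordinates in each summand and exchanging the summands. This action is faithful. The elementary symmetric functions identify $U/(\Sigma\times\Sigma)$ with $\mathbb A^4\times\mathbb A^4$, and the remaining involution exchanges the factors. By (1), $U/\Gamma\sim\mathbb A^8$.

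The product $\mathbb P(\operatorname{Mat}_3)\times U$ is a linearized vector bundle over the first factor. Over the second factor it is the projectivization of a linearized vector bundle. The group $\Gamma$ acts generically freely on both factors, so Lemma 2 applies twice:
$$Y_\Gamma\times\mathbb A^8\ \sim\ \big(\mathbb P(\operatorname{Mat}_3)\times U\big)/\Gamma\ \sim\ (U/\Gamma)\times\mathbb A^8\ \sim\ \mathbb A^{16}.$$

Combining this with (3) gives $M_9\sim\mathbb A^{24}$. All the groups, bundles and maps used are defined over $\mathbb Q$. This proves Theorem A. ∎

## 4. Proof of Theorem B

In this section $k=\mathbb C$, and the notation is independent of §3.

### 4.1. Harmonic quartics

Realize $Q$ as the quadric $x_1^2+\dots+x_4^2=0$ in $\mathbb P^3$. Then
$$\operatorname{Aut}(Q)=\operatorname{O}_4/\{\pm1\}\cong(\operatorname{PGL}_2\times\operatorname{PGL}_2)\rtimes\mathbb Z/2.$$
Let $G$ be this group or its identity component. Let $N\subset G$ be the finite subgroup represented by signed permutation matrices. In either case $N$ surjects onto $\mathfrak S_4$.

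Restriction to $Q$ identifies the 25-dimensional space $\mathcal H$ of harmonic quartics with $H^0(\mathcal O_Q(4,4))$. We regard $\mathcal H$ as the space of symmetric tensors $T=(T_{ijkl})$ satisfying $\sum_pT_{ijpp}=0$ for all $i,j$. We must show that $\mathbb P(\mathcal H)/G$ is rational.

For unordered pairs $i\ne j$, put
$$a_{ij}=T_{iijj},\qquad b_{ij}^p=T_{ijpp}\quad(1\le p\le4),\qquad c=T_{1234}.$$
The trace conditions become
$$\sum_pb_{ij}^p=0,\qquad T_{iiii}=-s_i,\quad\text{where } s_i=\sum_{j\ne i}a_{ij}.$$
This gives an $N$-stable decomposition $\mathcal H=\mathcal H_0\oplus R$. The summand $\mathcal H_0$ has dimension 6 and coordinates $a$. The summand $R$ has dimension $18+1=19$ and coordinates $(b,c)$.

### 4.2. The normal form of the branch curve

Define a symmetric $4\times4$ matrix $\Phi(T)$ by
$$\Phi_{ij}(T)=\sum_{p,q,r}T_{ipqr}T_{jpqr}.$$
It satisfies $\Phi(gT)=g\Phi(T)g^{-1}$ for $g\in\operatorname{O}_4$. We normalize $T$ by requiring $\Phi(T)$ to be diagonal.

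**Proposition 7.** $\mathbb P(\mathcal H)/G\sim\mathbb P(R)/N$.

*Proof.* **Step 1: the equations are linear in $a$.** Under the sign changes $x_i\mapsto\epsilon_ix_i$, the coordinates $a_{ij}$, $b_{ij}^p$ and $c$ have characters $1$, $\epsilon_i\epsilon_j$ and $\epsilon_1\epsilon_2\epsilon_3\epsilon_4$, respectively. For $i\ne j$, the quadratic form $\Phi_{ij}$ has character $\epsilon_i\epsilon_j$. It therefore contains no monomial of type $aa$ or $ac$.

So the six off-diagonal entries of $\Phi$ form a vector
$$D(b)\,a+u(b,c),$$
where $D(b)$ is a $6\times6$ matrix linear in $b$, and $u$ is quadratic. Put
$$Z_0=\{T:\ \det D(b)\ne0,\ \ a=-D(b)^{-1}u(b,c)\}.$$
This is the set of $T$ for which $\det D(b)\neq0$ and $\Phi(T)$ is diagonal. It is stable under $N$ and under scaling. The projection $\mathcal H\to R$ maps it isomorphically onto an open subset of $R$.

**Step 2: a point of $Z_0$ at which $\Phi$ is not scalar.** Specialize to
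$$c=0,\qquad b_{ij}^i=b_{ij}^j=y_{ij},\qquad b_{ij}^p=-y_{ij}\quad(p\ne i,j).$$
The table lists the contributions to $\Phi_{12}$, including the number of orderings of $pqr$. In it, $k$ runs over $\{3,4\}$ and $l$ is the other element of that set.

| $pqr$ | contributions, in the same order |
|---|---|
| $111,\ 222$ | $-s_1y_{12},\ \ -s_2y_{12}$ |
| $112,\ 122$ | $3a_{12}y_{12},\ \ 3a_{12}y_{12}$ |
| $1kk,\ 2kk$ | $-3a_{1k}y_{12},\ \ -3a_{2k}y_{12}$ |
| $11k,\ 22k,\ 12k,\ kkk,\ kll$ | $y_{1k}y_{2k}$ times $-3,\ -3,\ 6,\ 1,\ 3$ |
| $134,\ 234$ | $0,\ \ 0$ |

Summing and using symmetry, we obtain, for $\{i,j,k,l\}=\{1,2,3,4\}$,
$$\tfrac14\Phi_{ij}=y_{ij}(a_{ij}-a_{ik}-a_{il}-a_{jk}-a_{jl})+y_{ik}y_{jk}+y_{il}y_{jl}.\tag{4}$$
The same expansion on the diagonal gives
$$\Phi_{ii}=s_i^2+3\sum_{j\ne i}a_{ij}^2+10\sum_{j\ne i}y_{ij}^2+6\sum_{\substack{j<k\\ j,k\ne i}}y_{jk}^2.\tag{5}$$

By (4), $D(b)=4\operatorname{diag}(y_{ij})(I-J)$, where $J$ is the adjacency matrix of the octahedron whose vertices are the six pairs $ij$. The eigenvalues of $J$ are $4$, $0$ and $-2$. So $D(b)$ is invertible whenever all $y_{ij}$ are nonzero.

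Now take, for distinct $j,k\in\{2,3,4\}$,
$$y_{1j}=3,\qquad y_{jk}=1,\qquad a_{1j}=6,\qquad a_{jk}=-2.$$
Formula (4) gives
$$\tfrac14\Phi_{1j}=3(6-8)+6=0,\qquad \tfrac14\Phi_{jk}=(-2-8)+9+1=0.$$
Thus this point lies in $Z_0$. Formula (5) gives
$$\Phi_{11}=324+324+270+18=936,\qquad \Phi_{22}=4+132+110+114=360.$$

**Step 3: the slice.** By Steps 1 and 2, $Z_0$ is irreducible of dimension 19, and $\Phi_{11}-\Phi_{22}$ does not vanish identically on it. Since $N$ surjects onto $\mathfrak S_4$, the same holds for every $\Phi_{ii}-\Phi_{jj}$ with $i\ne j$. Let $Z\subset Z_0$ be the dense open subset where the four diagonal entries are distinct.

If $T$ and $gT$ both lie in $Z$, then $g$ carries the eigenlines of $\Phi(T)$ to those of $\Phi(gT)$. So $g$ permutes the coordinate axes, which means $g\in N$. In particular, the map $G\times Z\to\mathcal H$ has finite fibres. It is dominant because $6+19=25$.

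Lemma 1 now gives $\mathbb P(\mathcal H)/G\sim\mathbb P(Z)/N$. The projection identifies $\mathbb P(Z)$ equivariantly with a dense open subset of $\mathbb P(R)$. ∎

### 4.3. The finite quotient

Let $\mathfrak g=\mathfrak{so}_4$ be the space of skew-symmetric $4\times4$ matrices. The formula
$$T\longmapsto(T_{iiij}-T_{ijjj})_{i,j}$$
defines an $N$-equivariant linear surjection $R\to\mathfrak g$.

The group $G$ acts faithfully on $\mathfrak g\cong\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ by Lie algebra automorphisms. A scalar automorphism of this Lie algebra is the identity. Hence $N$ acts faithfully on $\mathbb P(\mathfrak g)$.

Suppose that $R'=\mathfrak g\oplus K$ is any representation of $N$ of dimension 19. A dense open subset of $\mathbb P(R')$ is the total space of the linearized bundle $\mathcal O(1)\otimes K$ on $\mathbb P(\mathfrak g)$. By Lemma 2,
$$\mathbb P(R')/N\sim\big(\mathbb P(\mathfrak g)/N\big)\times\mathbb A^{13}.$$

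This applies to $R$, by complete reducibility. It also applies to $\mathfrak g^{\oplus2}\oplus\mathfrak d\oplus\mathbb C^3$, where $\mathfrak d$ is the space of diagonal $4\times4$ matrices and $\mathbb C^3$ is a trivial representation. Comparing the two gives
$$\mathbb P(R)/N\sim\big((\mathfrak g^{\oplus2}\oplus\mathfrak d)/N\big)\times\mathbb A^2.\tag{6}$$

Let $\mathfrak s$ be the ten-dimensional space of symmetric $4\times4$ matrices. If such a matrix has distinct eigenvalues, its eigenvectors are pairwise orthogonal and non-isotropic, so it is diagonalized by $\operatorname{SO}_4$. Apply Lemma 1 to the locus in $\mathfrak g^{\oplus2}\oplus\mathfrak s$ where the last component is diagonal with distinct entries. This gives
$$(\mathfrak g^{\oplus2}\oplus\mathfrak d)/N\sim(\mathfrak g^{\oplus2}\oplus\mathfrak s)/G.\tag{7}$$

Finally, write $\mathfrak g^{\oplus2}=\mathfrak{sl}_2^{\oplus2}\times\mathfrak{sl}_2^{\oplus2}$. Each factor is the representation of $\operatorname{PGL}_2\cong\operatorname{SO}_3$ on pairs of vectors in $\mathbb C^3$. A general pair has trivial stabilizer, and its orbit is determined by the three entries of its Gram matrix.

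So the identity component of $G$ acts generically freely on $\mathfrak g^{\oplus2}$, with quotient $\mathbb A^3\times\mathbb A^3$. The other component, if present, exchanges the two factors of this quotient. Thus $G$ acts generically freely, and $\mathfrak g^{\oplus2}/G\sim\mathbb A^6$ by (1). Lemma 2 gives
$$(\mathfrak g^{\oplus2}\oplus\mathfrak s)/G\sim\mathbb A^6\times\mathbb A^{10}.$$

Together with (6), (7) and Proposition 7, this shows that $\mathbb P(\mathcal H)/G\sim\mathbb A^{18}$. This proves Theorem B. ∎

## References

[BK] F. Bogomolov, P. Katsylo, *Rationality of some quotient varieties*, Mat. Sb. 126 (1985).

[Bö] C. Böhning, *The rationality problem in invariant theory*, arXiv:0904.0899.

[CL] S. Canning, H. Larson, *The Chow rings of the moduli spaces of curves of genus 7, 8, and 9*, arXiv:2104.05820.

[FV] G. Farkas, A. Verra, *The moduli space of curves of genus 16 is uniruled*, arXiv:2610.12364.

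[GHP] P. Görlach, E. Hubert, T. Papadopoulo, *Rational invariants of even ternary forms under the orthogonal group*, Found. Comput. Math. 19 (2019).

[Ig] J. Igusa, *Arithmetic variety of moduli for genus two*, Ann. of Math. 72 (1960).

[IR] A. Iliev, K. Ranestad, *Geometry of the Lagrangian Grassmannian LG(3,6) with applications to Brill–Noether loci*, Michigan Math. J. 53 (2005).

[K1] P. Katsylo, *Rationality of the moduli variety of curves of genus 5*, Mat. Sb. 182 (1991).

[K2] P. Katsylo, *Rationality of the moduli variety of curves of genus 3*, Comment. Math. Helv. 71 (1996).

[Ma1] S. Ma, *Rationality of the moduli spaces of 2-elementary K3 surfaces*, J. Algebraic Geom. 24 (2015); arXiv:1110.5110.

[Ma2] S. Ma, *Rationality of fields of invariants for some representations of SL₂ × SL₂*, Compositio Math. 149 (2013).

[MZ] R. Miranda, A. Zanardini, *The moduli space of rational elliptic surfaces of index two*, arXiv preprint, November 2021.

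[Mu] S. Mukai, *Curves and symmetric spaces, II*, Ann. of Math. 172 (2010), 1539–1558.

[SB1] N. Shepherd-Barron, *The rationality of certain spaces associated to trigonal curves*, Proc. Sympos. Pure Math. 46 (1987).

[SB2] N. Shepherd-Barron, *The rationality of some moduli spaces of plane curves*, Compositio Math. 67 (1988).

[SB3] N. Shepherd-Barron, *Invariant theory for S₅ and the rationality of M₆*, Compositio Math. 70 (1989).

[Sw] D. Swinarski, *Invariant polynomials and Mukai's models of moduli spaces of curves and K3 surfaces*, arXiv:2606.14339.

[Ve] A. Verra, *Rational parametrizations of moduli spaces of curves*, arXiv:1112.6095.
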